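\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bG}{\mathbf G}

\title{Common Covers of Incommensurable Ball Quotients\\ via Lyapunov Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Two arithmetic lattices with Zariski dense intersection are commensurable. We show
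that non-arithmetic complex hyperbolic lattices can violate this principle in a
strong way. Let \(\Gamma_1,\dots,\Gamma_k\subset\PU(n,1)\) be integral lattices in
the same algebraic group over a totally real field, and let \(\lambda(\Gamma_i)\)
be the total Lyapunov exponent of the Galois conjugates of \(\Gamma_i\). If
\[
   \lambda=\lambda(\Gamma_1)+\dots+\lambda(\Gamma_k)<1,
\]
then the limit set of \(\Gamma_1\cap\dots\cap\Gamma_k\) is the whole sphere, and
its critical exponent is at least \(n(2-\lambda)\). In the other direction, two
cocompact integral lattices whose intersection has the maximal exponent \(2n\) are
commensurable.

It follows that three Deligne--Mostow surfaces, no two of which have a common
finite cover, have a common cover whose limit set is all of \(S^3\). We also obtain
incommensurable lattices with Zariski dense intersection in \(\PU(3,1)\). Finally,
any two non-arithmetic lattice Veech groups from the stratum \(\mathcal H(2)\),
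placed in \(\SL_2\) of the same quadratic field, meet in a Fuchsian group of the
first kind.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 22E40; Secondary 32Q30, 14D07, 37D40, 32G15.

\medskip
\noindent\textbf{Keywords.}
Ball quotients, non-arithmetic lattices, commensurability, Lyapunov exponents,
Deligne--Mostow lattices, Veech groups.

\section{Introduction}

\subsection{Intersection and converse statements}

Uniformization attaches a lattice to a variety. In the equivalence of categories of
Jiang and Li \cite{JL}, finite coverings of log-root pairs correspond to
finite-index inclusions of lattices in \(\PU(n,1)\), and those authors ask which
data recover the lattice. This paper studies a group-theoretic form of that
problem: is a ball quotient determined, up to finite covers, by a Zariski dense
subgroup of its lattice?

Among arithmetic lattices the answer is yes, by the commensurability criterion of
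Gromov and Piatetski-Shapiro \cite[\S1.6]{GPS}. For general real hyperbolic
lattices it is no, because incommensurable manifolds can be glued from the same
pieces along totally geodesic hypersurfaces. For \(n\ge2\) the ball \(\bB^n\) has no
totally geodesic real hypersurfaces, so one might expect the criterion to hold for
all complex hyperbolic lattices. We prove that it fails in \(\PU(2,1)\) and
\(\PU(3,1)\), and that the failure is forced by a numerical inequality.

Put \(G=\PU(n,1)\), with \(n\ge1\). Give \(\bB^n\) the metric of holomorphic
sectional curvature \(-4\), and denote the origin by \(o\). The critical exponent
\(\delta(\Lambda)\) of a discrete group \(\Lambda\subset G\) is the abscissa of
convergence of \(\sum_{h\in\Lambda}e^{-s\,d(o,ho)}\). Lattices have exponent \(2n\).

Let \(F\subset\R\) be a totally real number field, and let \(\bG\) be an adjoint
\(F\)-group with \(\bG(\R)^0=G\). A lattice \(\Gamma\subset G\) is called
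\emph{integral} in \(\bG\) if \(\Gamma\subset\bG(F)\) and \(\Ad\Gamma\) preserves an
\(\mathcal O_F\)-lattice in the Lie algebra of \(\bG\). For \(n\ge2\), every lattice
is integral in some \(\bG\); see \cite{BFMS,BU}, which build on work of Simpson and
of Esnault--Groechenig.

Definition~\ref{def:lambda} attaches to an integral lattice a number
\(\lambda(\Gamma)\ge0\). It measures the growth of the Galois conjugates of
\(\Gamma\) along a typical geodesic, and it vanishes when these conjugates are
bounded. Suppose that each unbounded conjugate is the monodromy of a weight-one
variation of Hodge structure of signature \((1,n)\), with Hodge line bundle
\(L_\sigma\). Then, by Kappes and M\"oller \cite[Theorem~1.1]{KM},
\begin{equation}\label{eq:KM}
   \lambda(\Gamma)=\sum_{\sigma\ne\mathrm{id}}\frac{L_\sigma\cdot L^{n-1}}{L^n},
\end{equation}
where \((n+1)L\) is the log canonical class of the ball quotient. In this case
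\(\lambda(\Gamma)\) is a ratio of parabolic degrees.

The argument has three steps. A point of \(\bB^n\) near all the orbits
\(\Gamma_io\) first determines elements \(\gamma_i\in\Gamma_i\), and the quotients
\(\gamma_1^{-1}\gamma_i\) are integral and bounded in \(G\). Next, the Lyapunov
exponents bound the Galois conjugates of these quotients. On a sphere of radius
\(t\) they therefore take at most about \(e^{2n\lambda t}\) typical values, where
\(\lambda=\sum\lambda(\Gamma_i)\). Finally, the sphere has area about
\(e^{2nt}\), and each repeated value gives an element common to all the lattices.

\begin{theorem}\label{thm:main}
Let \(\Gamma_1,\dots,\Gamma_k\) be integral lattices in \(\bG\), with \(k\ge2\),
and assume that
\[
   \lambda:=\lambda(\Gamma_1)+\dots+\lambda(\Gamma_k)<1.
\]
Then \(\Lambda=\Gamma_1\cap\dots\cap\Gamma_k\) has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
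\item Its limit set is all of \(\partial\bB^n\). In particular, \(\Lambda\) is
Zariski dense in \(G\).
\item Its critical exponent satisfies \(\delta(\Lambda)\ge n(2-\lambda)>n\).
\end{enumerate}
\end{theorem}

No condition is placed on the relative position of the lattices. The hypotheses
are preserved when the \(\Gamma_i\) are conjugated independently by elements of
\(\bG(F)\cap G\). Thus a lattice with \(\lambda(\Gamma)<1/2\) meets \emph{every}
rational conjugate of itself in a group with full limit set. By comparison,
Margulis's theorem \cite{Margulis} says that \(\Gamma\) is arithmetic if all these
intersections have finite index.

In the cocompact case, the maximal value of the exponent does detect
commensurability.

\begin{theorem}\label{thm:converse}
Let \(\Gamma_1,\Gamma_2\) be cocompact integral lattices in \(\bG\). If
\(\delta(\Gamma_1\cap\Gamma_2)=2n\), then \(\Gamma_1\) and \(\Gamma_2\) are
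commensurable.
\end{theorem}

\subsection{Deligne--Mostow lattices and Veech groups}

For a tuple \(w\) of \(n+3\) integers with sum \(24\), let
\(\Gamma_w\subset\PU(n,1)\) be the Deligne--Mostow group with weights \(w_i/12\)
\cite{DM}. The four groups below are non-arithmetic lattices, integral over
\(F=\Q(\sqrt3)\).
\[
\begin{array}{c|c|c|c}
 w & n & \text{cocompact} & \lambda(\Gamma_w)\\ \hline
 (3,3,3,7,8)   & 2 & \text{yes} & 5/13\\
 (3,3,5,6,7)   & 2 & \text{no}  & 5/17\\
 (4,4,4,5,7)   & 2 & \text{no}  & 7/22\\
 (3,3,3,3,5,7) & 3 & \text{no}  & 25/93
\end{array}
\]

\begin{theorem}\label{thm:DM}
Both \(\PU(2,1)\) and \(\PU(3,1)\) contain incommensurable lattices with Zariski
dense intersection. More precisely:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let \(\Gamma\) be one of the four lattices above, and let \(\bG\) be its
\(F\)-group. For every \(g\in\bG(F)\), the group \(\Gamma\cap g\Gamma g^{-1}\) has
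full limit set and critical exponent at least \(2n(1-\lambda(\Gamma))\). It has
infinite index in \(\Gamma\) for all \(g\) outside a discrete subgroup of \(G\).
\item No two of the three lattices in \(\PU(2,1)\) are commensurable, even after
conjugation. Nevertheless, they have conjugates whose triple intersection has limit
set \(S^3\).
\end{enumerate}
\end{theorem}

Thus these three orbifold surfaces, one compact and two with cusps, are covered by
a single complex hyperbolic orbifold which equals its own convex core.

In dimension one, Theorem~\ref{thm:main} applies to infinite families.

\begin{theorem}\label{thm:Veech}
Let \(F\) be a real quadratic field. Let \(\Gamma_1,\Gamma_2\subset\SL_2(F)\) be
lattice Veech groups, with trace field \(F\), of genus two translation surfaces
with a double zero. Then \(\Gamma_1\cap\Gamma_2\) is a Fuchsian group of the first
kind. It is infinitely generated unless \(\Gamma_1\) and \(\Gamma_2\) are
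commensurable.
\end{theorem}

For example, the Hecke triangle group of type \((2,5,\infty)\) meets each of its
\(\SL_2(\Q(\sqrt5))\)-conjugates in a group of the first kind.

\begin{remark}\label{rem:earlier}
To the best of my knowledge, the question of which rank one groups contain
incommensurable lattices with Zariski dense intersection goes back to Fisher. See
\cite{FLMS,Fisher} for real hyperbolic hybrids and the surrounding problems. The
complex hyperbolic hybrids of \cite{PW,Wells} are of a different kind: they are
generated by lattices acting on proper sub-balls.

Slow growth of Galois conjugates has been used before, for instance in McMullen's
determination of the cusps of quadratic Veech groups \cite{McMullen} and in the
study of traces of semi-arithmetic groups \cite{SW}. The relation between volume
growth of a quotient and the boundary action goes back to Sullivan
\cite{Sullivan}. The Lyapunov exponents used in the applications are due to Kappes
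and M\"oller \cite{KM} and to Bainbridge \cite{Bainbridge}. The new ingredient is
the arithmetic bound on the growth of the common cover,
Proposition~\ref{prop:collision}.

The method needs \(\lambda<1\). It does not decide whether the commensurability
criterion fails for every non-arithmetic lattice, and it produces no new lattices.
\end{remark}

\section{Arithmetic and Dynamical Set-Up}

\subsection{Heights of Galois conjugates}

Put
\[
   G'=\prod_{\sigma\ne\mathrm{id}}\bG^\sigma(\R),
\]
where \(\sigma\) runs over the other real embeddings of \(F\). The image of
\(\gamma\in\bG(F)\) in \(G'\) is denoted by \(\gamma'\).

Fix an \(\mathcal O_F\)-lattice \(M\) in the Lie algebra \(\mathfrak g\) of
\(\bG\), and let \(\Delta\subset\bG(F)\cap G\) be its stabilizer. Since \(M\) is a
\(\Z\)-lattice in \(\mathfrak g\otimes_\Q\R\) and \(\Ad\) is faithful, the map
\(\gamma\mapsto(\gamma,\gamma')\) embeds \(\Delta\) as a discrete subgroup of
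\(G\times G'\). A group which preserves another lattice \(M_1\) permutes the
finitely many lattices between \(NM_1\) and \(N^{-1}M_1\), for any integer
\(N\ge1\). Hence every integral lattice has a finite-index subgroup contained in
\(\Delta\).

Choose a Cartan involution of \(G'\). Let \(K'\) be the corresponding maximal
compact subgroup, put \(S=G'/K'\), and give the Lie algebra of \(G'\) the
associated Euclidean norm. Define
\[
   \ell(g)=\log\Bigl\|\textstyle\bigwedge^\bullet\Ad g\Bigr\|,\qquad g\in G'.
\]
This is the sum of the logarithms of those singular values of \(\Ad g\) which
exceed \(1\). The function \(\ell\) is proper, subadditive, symmetric and
\(K'\)-bi-invariant, and it vanishes exactly on \(K'\). Therefore
\[
   \ell(gK',hK'):=\ell(g^{-1}h)
\]
is an invariant distance on \(S\). It is bi-Lipschitz to the Riemannian distance.
On a factor \(\PU(n,1)\) it is \(2n\) times the distance of \(\bB^n\), because a
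translation of length \(t\) has expanding singular values \(e^t\), with
multiplicity \(2n-2\), and \(e^{2t}\).

Let \(B_T=\{g\in G':\ell(g)\le T\}\), and let \(r\) be the real rank of \(G'\). In
Cartan coordinates the Haar density is
\[
   \prod_{\alpha>0}(\sinh\alpha(Y))^{m_\alpha}
   \le \exp\Bigl(\sum_{\alpha>0}m_\alpha\alpha(Y)\Bigr)=e^{\ell(\exp Y)},
\]
for \(Y\) in the positive Weyl chamber. Consequently
\begin{equation}\label{eq:volume}
   \vol(B_T)\le C(1+T)^re^T.
\end{equation}

\begin{lemma}\label{lem:count}
Fix \(D>0\) and \(k\ge2\). For \(T_1,\dots,T_k\ge0\), consider the tuples
\((\gamma_1,\dots,\gamma_k)\in\Delta^k\) such that
\[
   d(\gamma_1o,\gamma_io)\le2D,\qquad \ell(\gamma_i')\le T_i\qquad(1\le i\le k).
\]
On these tuples, \((\gamma_1^{-1}\gamma_2,\dots,\gamma_1^{-1}\gamma_k)\) takes at
most
\[
   C\prod_{i=1}^k(1+T_i)^re^{T_i}
\]
values, where \(C\) does not depend on the \(T_i\).
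\end{lemma}

\begin{proof}
Choose a maximal family of elements \(m\in B_{T_1}\) whose images in \(S\) have
mutual distances greater than \(1\). The sets \(mB_1\) cover \(B_{T_1}\). The sets
\(mB_{1/2}\) are disjoint and lie in \(B_{T_1+1}\). By \eqref{eq:volume}, the
family has at most \(C(1+T_1)^re^{T_1}\) members.

Fix a member \(m\), and consider the tuples with \((\gamma_1')^{-1}\in mB_1\). Put
\(Q=\{g\in G:d(o,go)\le2D\}\). For \(i\ge2\), the element
\(\gamma_1^{-1}\gamma_i\in\Delta\) lies in
\[
   Q\times mB_{T_i+1}\subset G\times G'.
\]
Choose a relatively compact neighbourhood \(O\times O'\) of the identity, with
\(O'\subset B_1\), whose left translates by \(\Delta\) are disjoint. Its translates
by the points of \(\Delta\) in the displayed set lie in \(QO\times mB_{T_i+2}\).
By \eqref{eq:volume}, there are at most \(C(1+T_i)^re^{T_i}\) such points,
uniformly in \(m\). Multiply over \(i\ge2\) and sum over \(m\).
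\end{proof}

\subsection{The total Lyapunov exponent}

\begin{lemma}\label{lem:map}
Let \(\Gamma\) be a neat integral lattice. There is a Lipschitz map
\(f:\bB^n\to S\) such that \(f(\gamma x)=\gamma'f(x)\) for all
\(\gamma\in\Gamma\).
\end{lemma}

\begin{proof}
Equivariant maps are sections of a flat bundle over \(\Gamma\backslash\bB^n\) with
contractible fibre \(S\). It suffices to construct a smooth section with bounded
derivative on each of the finitely many cusp neighbourhoods. After shrinking these
neighbourhoods, the section extends smoothly over the compact remainder.

Write a horoball at a cusp as \(\{ua_tx_0:u\in N,\ t\ge0\}\), where \(N\) is the
horospherical group and \(a_t\) translates towards the cusp at unit speed. By
neatness, the cusp stabilizer is a lattice in \(N\). Its image in \(G'\) is
unipotent, so it lies in the unipotent radical \(N'\) of a minimal parabolic
subgroup. By Malcev's theorem, \(\gamma\mapsto\gamma'\) extends from this lattice
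to a Lie homomorphism \(\rho:N\to N'\). Choose a split one-parameter subgroup
\(b_t\) of \(G'\) with
\[
   |\Ad(b_{-t})Y|\le Ce^{-2t}|Y|\qquad(Y\in\operatorname{Lie}N',\ t\ge0),
\]
and put \(f(ua_tx_0)=\rho(u)b_tK'\). This map is equivariant for the cusp
stabilizer, and its derivative in \(t\) is bounded. The tangent vector defined by
\(X\in\operatorname{Lie}N\) has length at least \(ce^{-2t}|X|\), and its image has
length at most \(Ce^{-2t}|X|\). Hence \(df\) is bounded.
\end{proof}

For \(\xi\in\partial\bB^n\), let \(c_\xi\) be the unit-speed ray from \(o\) to
\(\xi\). The sphere \(\partial\bB^n\) carries its rotation-invariant probability
measure \(\nu\).

\begin{definition}\label{def:lambda}
Let \(\Gamma\) be an integral lattice, and let \(f\) be a Lipschitz map which is
equivariant for a finite-index subgroup. The \emph{total Lyapunov exponent} of
\(\Gamma\) is the \(\nu\)-almost sure limit
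\[
   \lambda(\Gamma)=\lim_{t\to\infty}\frac{\ell\bigl(f(o),f(c_\xi(t))\bigr)}{2nt}.
\]
\end{definition}

\begin{lemma}\label{lem:lambda}
The limit exists and is constant almost everywhere. It does not depend on \(f\). It
is unchanged by passing to a finite-index subgroup, or by conjugating \(\Gamma\) by
an element of \(\bG(F)\cap G\).
\end{lemma}

\begin{proof}
For a geodesic \(c\), the quantity \(\ell(f(c(0)),f(c(t)))\) is a subadditive
cocycle over the geodesic flow of the finite-volume quotient, and it is bounded by
\(Ct\). This flow is mixing for the Liouville measure. Kingman's theorem therefore
gives a constant limit for almost every geodesic. Rays with the same endpoint
remain at bounded distance and \(f\) is Lipschitz. So the existence and value of
the limit depend only on the endpoint, and Fubini's theorem gives the first
assertion.

The distance between two continuous equivariant maps is bounded over compact
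subsets of the quotient, and almost every geodesic returns to such a subset at
arbitrarily large times. This gives independence of \(f\) and of the finite-index
subgroup. For the conjugate \(g\Gamma g^{-1}\), use the map
\(x\mapsto g'f(g^{-1}x)\).
\end{proof}

Suppose that all non-compact factors of \(G'\) are locally isomorphic to
\(\PU(n,1)\). A translation of length \(t\) has norm \(e^t\) in the standard
representation. Hence \(\lambda(\Gamma)\) is the sum of the top Lyapunov exponents
of the conjugates of the standard representation, normalized so that the standard
representation itself has top exponent \(1\). This is the normalization of
\cite{KM} and \cite{Bainbridge}. If a holomorphic period map is available, it is
Lipschitz by the Schwarz lemma and may be taken as \(f\).

\section{Growth of the Common Cover}

\begin{convention}\label{conv}
In this section and the next, each \(\Gamma_i\) is replaced by a neat finite-index
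subgroup contained in \(\Delta\), and \(f_i\) is a map as in Lemma~\ref{lem:map}.
This replaces \(\Lambda=\bigcap\Gamma_i\) by a finite-index subgroup. It changes
neither the limit set, nor the critical exponent, nor the numbers
\(\lambda_i=\lambda(\Gamma_i)\).
\end{convention}

\subsection{Large spheres in the common cover}

The next statement holds for every value of \(\lambda=\sum\lambda_i\).

\begin{proposition}\label{prop:collision}
There is \(D>0\) with the following property. Let \(\varepsilon>0\), and let
\(U\subset\partial\bB^n\) have positive measure. Then there are \(c>0\) and
arbitrarily large \(t\) for which one can find a finite set
\(Z\subset\{c_\xi(t):\xi\in U\}\) and a partition of \(Z\) such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item distinct points of \(Z\) have distance greater than \(4D\), and
\(\#Z\ge ce^{2nt}\);
\item the partition has at most \(e^{2n(\lambda+\varepsilon)t}\) classes;
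\item if \(z,w\) are in the same class, then \(d(hz,w)\le2D\) for some
\(h\in\Lambda\).
\end{enumerate}
\end{proposition}

\begin{proof}
Call a point of \(\bB^n\) \emph{thick} if it is within distance \(D\) of each orbit
\(\Gamma_io\). Choose \(D>1\) so large that, in every
\(\Gamma_i\backslash\bB^n\), the ball of radius \(D-1\) about the image of \(o\)
contains more than the fraction \(1-1/(8k)\) of the volume. Asymptotic rays
converge to each other after a shift of time. Birkhoff's theorem therefore shows
that, for almost every \(\xi\), the times at which \(c_\xi\) is thick have lower
density at least \(7/8\).

Put \(\eta=\varepsilon/(2k)\). By this observation and Lemma~\ref{lem:lambda},
there are \(R_0\) and a subset \(U'\subset U\) of positive measure with the
following two properties. For \(\xi\in U'\) and \(R\ge R_0\), the thick times in
\([0,R]\) have measure at least \(3R/4\). For \(\xi\in U'\) and \(t\ge R_0\),
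\begin{equation}\label{eq:typical}
   \ell\bigl(f_i(o),f_i(c_\xi(t))\bigr)\le2n(\lambda_i+\eta)t\qquad(1\le i\le k).
\end{equation}
Let \(R\ge2R_0\). For each \(\xi\in U'\), at least half of the times in
\([R/2,R]\) are thick. By Fubini's theorem there is \(t\in[R/2,R]\) for which
\[
   U_t=\{\xi\in U':c_\xi(t)\text{ is thick}\}
\]
has measure at least \(\nu(U')/2\).

Let \(Z\) be a maximal subset of \(\{c_\xi(t):\xi\in U_t\}\) with mutual distances
greater than \(4D\). The sphere of radius \(t\) has area comparable to
\(e^{2nt}\). So the directions \(\xi\) for which \(c_\xi(t)\) lies in a given ball
of radius \(4D\) have measure at most \(Ce^{-2nt}\). Maximality of \(Z\) now gives
(i).

For \(z\in Z\), choose \(\gamma_i(z)\in\Gamma_i\) with
\(d(z,\gamma_i(z)o)\le D\). Since \(f_i\) is equivariant and Lipschitz, the point
\(\gamma_i(z)'f_i(o)\) is at bounded distance from \(f_i(z)\). Thus
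\eqref{eq:typical} gives
\[
   \ell(\gamma_i(z)')\le2n(\lambda_i+\eta)t+C.
\]
Partition \(Z\) according to the value of
\[
   \bigl(\gamma_1(z)^{-1}\gamma_2(z),\dots,\gamma_1(z)^{-1}\gamma_k(z)\bigr).
\]
By Lemma~\ref{lem:count}, there are at most
\(C(1+t)^{kr}e^{2n(\lambda+\varepsilon/2)t}\) classes. This gives (ii) for large
\(t\).

If \(z\) and \(w\) are in the same class, then
\[
   h:=\gamma_1(w)\gamma_1(z)^{-1}=\gamma_i(w)\gamma_i(z)^{-1}
   \qquad\text{for every }i.
\]
Hence \(h\in\Lambda\). It sends \(\gamma_1(z)o\) to \(\gamma_1(w)o\), so
\(d(hz,w)\le2D\). This is (iii).
\end{proof}

\subsection{The limit set and the critical exponent}

We need one standard estimate in the ball.

\begin{lemma}\label{lem:sphere}
Let \(s>n\), and let \(Z\) be a \(1\)-separated subset of the sphere of radius
\(t\) about \(o\). For every \(y\in\bB^n\),
\[
   \sum_{z\in Z}e^{-s\,d(z,y)}\le C_s\,e^{st}e^{-s\,d(o,y)}.
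\]
\end{lemma}

\begin{proof}
Write \(d(z,y)=t+d(o,y)-2(z|y)\), where the Gromov product satisfies
\(0\le(z|y)\le\min(t,d(o,y))\). Suppose that \((z|y)\ge j\). Since triangles are
thin, \(z\) is within \(t-j+C\) of the point of \([o,y]\) at distance \(j\) from
\(o\). There are at most \(Ce^{2n(t-j)}\) such points of \(Z\). Grouping the terms
by the integer part of \((z|y)\) bounds the sum by
\[
   Ce^{-st}e^{-s\,d(o,y)}\sum_{0\le j\le t}e^{2sj}e^{2n(t-j)}.
\]
As \(s>n\), the last sum is at most \(C_se^{2st}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(\varepsilon>0\) with \(\lambda+\varepsilon<1\).

\medskip
\noindent\emph{Proof of \textup{(1).}}
Suppose that the complement \(\Omega\) of the limit set is non-empty, and choose a
compact set \(U\subset\Omega\) of positive measure. Let \(A\) be the closure, in
the closed ball, of the \(2D\)-neighbourhood of the union of the rays \(c_\xi\),
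\(\xi\in U\). It is a compact subset of \(\bB^n\cup\Omega\). The group \(\Lambda\)
acts properly discontinuously on \(\bB^n\cup\Omega\). So only finitely many of its
elements, say \(m\), satisfy \(hA\cap A\ne\emptyset\).

Apply Proposition~\ref{prop:collision} to \(U\), and fix \(z\in Z\). For each
\(w\) in the class of \(z\), choose \(h_w\in\Lambda\) with \(d(h_wz,w)\le2D\). The
elements \(h_w\) are distinct by (i). Both \(z\) and \(h_wz\) lie in \(A\), so the
class has at most \(m\) elements. It follows that
\[
   ce^{2nt}\le\#Z\le m\,e^{2n(\lambda+\varepsilon)t}
\]
for arbitrarily large \(t\), a contradiction. Hence the limit set is
\(\partial\bB^n\).

A proper connected algebraic subgroup of \(G\) fixes a point of the closed ball or
preserves a proper totally geodesic subspace. A discrete group with full limit set
does neither, and the same is true of its finite-index subgroups. Thus \(\Lambda\)
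is Zariski dense.

\medskip
\noindent\emph{Proof of \textup{(2).}}
Let \(s>\max(\delta(\Lambda),n)\), and put
\[
   \Phi(x)=\sum_{h\in\Lambda}e^{-s\,d(x,ho)}<\infty.
\]
Apply Proposition~\ref{prop:collision} to \(U=\partial\bB^n\), and let
\(m_1,m_2,\dots\) be the sizes of the classes. Summing Lemma~\ref{lem:sphere} over
the points \(y=ho\) gives
\begin{equation}\label{eq:upper}
   \sum_{z\in Z}\Phi(z)\le C_s\,e^{st}\,\Phi(o).
\end{equation}
Suppose that \(z\) lies in a class of size \(m_j\). The \(m_j\) distinct elements
\(h_w\) satisfy
\[
   d(z,h_w^{-1}o)=d(h_wz,o)\le t+2D.
\]
Hence \(\Phi(z)\ge m_je^{-s(t+2D)}\). By Cauchy--Schwarz and properties (i) and
(ii),
\begin{equation}\label{eq:lower}
   \sum_{z\in Z}\Phi(z)\ge e^{-s(t+2D)}\sum_jm_j^2
   \ge c^2\,e^{-s(t+2D)}\,e^{4nt-2n(\lambda+\varepsilon)t}.
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower} as \(t\to\infty\) gives
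\(s\ge n(2-\lambda-\varepsilon)\). Now let \(\varepsilon\to0\), and let \(s\)
decrease to \(\max(\delta(\Lambda),n)\). We obtain
\[
   \max(\delta(\Lambda),n)\ge n(2-\lambda).
\]
The right-hand side exceeds \(n\), so the maximum is \(\delta(\Lambda)\).
\end{proof}

\section{The Converse}

We use two published results. The first is due to Coulon, Dal'Bo and Sambusetti
\cite{CDS}. If \(\Gamma\) acts properly and cocompactly on a
\(\mathrm{CAT}(-1)\) space, then a subgroup \(\Lambda\) has the same critical
exponent as \(\Gamma\) if and only if \(\Gamma/\Lambda\) carries a
\(\Gamma\)-invariant mean. The second is Furstenberg's lemma
\cite[\S3.2]{Zimmer}. In a non-compact simple real algebraic group, the stabilizer
of a probability measure on a non-trivial flag variety is compact or lies in a
proper algebraic subgroup. In either case it is not Zariski dense.

\begin{lemma}\label{lem:proper}
Assume that \(\Gamma_2\) is cocompact, and put
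\(\Lambda=\Gamma_1\cap\Gamma_2\). The formula
\[
   p(\gamma\Lambda)=\gamma'f_2(\gamma^{-1}o)
\]
defines a map \(p:\Gamma_1/\Lambda\to S\) under which bounded sets have finite
preimage. For each \(a\in\Gamma_1\), the distance between \(p(ax)\) and
\(a'p(x)\) is bounded independently of \(x\).
\end{lemma}

\begin{proof}
The map is well defined because \(f_2\) is \(\Lambda\)-equivariant. For
\(x=\gamma\Lambda\),
\[
   \ell\bigl(p(ax),a'p(x)\bigr)
   =\ell\bigl(f_2(\gamma^{-1}a^{-1}o),f_2(\gamma^{-1}o)\bigr)\le C\,d(o,ao).
\]
By cocompactness there is \(\gamma_2\in\Gamma_2\) with \(\gamma_2o\) at uniformly
bounded distance from \(\gamma^{-1}o\). Then \(\gamma\gamma_2\in\Delta\) lies in a
fixed compact subset of \(G\), and \((\gamma\gamma_2)'f_2(o)\) is at bounded
distance from \(p(x)\). If \(p(x)\) ranges over a bounded set, discreteness of
\(\Delta\) in \(G\times G'\) leaves finitely many possibilities for
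\(\gamma\gamma_2\). This element determines the coset \(\gamma\Gamma_2\), and hence
\(x\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Suppose that \(\delta(\Lambda)=2n\) and that \(\Gamma_1/\Lambda\) is infinite. By
\cite{CDS}, there is a \(\Gamma_1\)-invariant mean on \(\Gamma_1/\Lambda\). It
vanishes on finite sets, since the action is transitive on an infinite set.

Let \(\overline S\) be the visual compactification of \(S\). Applying the mean to
the functions \(\varphi\circ p\), for \(\varphi\in C(\overline S)\), defines a
probability measure on \(\overline S\). By Lemma~\ref{lem:proper}, this measure is
carried by \(\partial S\). The same lemma shows that
\[
   \varphi(p(ax))-\varphi(a'p(x))\longrightarrow0
\]
as \(x\) leaves every finite set. So the measure is invariant under the image of
\(\Gamma_1\) in \(G'\).

After passing to a finite-index subgroup, assume that this image lies in the
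identity component of \(G'\). The orbits of that component on \(\partial S\) are
non-trivial flag varieties. They are the fibres of the continuous map from
\(\partial S\) to a Weyl chamber at infinity. An ergodic component of our measure
is therefore carried by one orbit. Projecting to a factor gives a
\(\Gamma_1^\sigma\)-invariant probability measure on a non-trivial flag variety of
some non-compact \(\bG^\sigma(\R)\).

By Borel density, \(\Gamma_1\) is Zariski dense in \(\bG\), and so
\(\Gamma_1^\sigma\) is Zariski dense in \(\bG^\sigma\). This contradicts
Furstenberg's lemma. Hence \(\Lambda\) has finite index in \(\Gamma_1\). It is
then a lattice, and it also has finite index in \(\Gamma_2\).
\end{proof}

\section{The Deligne--Mostow and Veech Examples}

\subsection{The rational structure}

Put \(\zeta=e^{2\pi i/12}\), \(E=\Q(\zeta)\) and \(F=\Q(\sqrt3)\). We recall the
following facts from \cite{DM}. The group \(\Gamma_w\) is the projective image of a
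group preserving a \(\Z[\zeta]\)-lattice and a Hermitian form \(H_w\) of rank
\(n+1\) over \(E\). At the embedding \(\zeta\mapsto\zeta^j\), the signature of
\(H_w\) is, up to order,
\begin{equation}\label{eq:signature}
   \Bigl(\sum_i\{jw_i/12\}-1,\ \sum_i\{-jw_i/12\}-1\Bigr),
\end{equation}
where braces denote fractional parts. Thus \(\Gamma_w\) is integral in the
\(F\)-group \(\PU(H_w)\). For the four tuples in the table, \(\Gamma_w\) is a
non-arithmetic lattice. It is cocompact exactly when no subset of the \(w_i\) has
sum \(12\). In all four cases, \eqref{eq:signature} is \((1,n)\) up to order at
both real places of \(F\).

\begin{lemma}\label{lem:same-group}
The three lattices of the table with \(n=2\) can be conjugated in \(\PU(2,1)\) to
be integral in a single \(F\)-group.
\end{lemma}

\begin{proof}
Multiplying \(H_w\) by an element of \(F^\times\) does not change \(\PU(H_w)\). We
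may therefore assume that its signature is \((2,1)\) at both real places. Its
determinant \(\beta\) is then totally negative. Multiplying the form by the totally
positive number \(-\beta\) preserves the signatures and changes the determinant to
\(-\beta^4\). This equals \(-1\) modulo norms from \(E\).

By Landherr's theorem \cite[Chapter~10]{Scharlau}, Hermitian forms over \(E/F\)
are classified by their rank, their signatures, and their determinant modulo norms.
Each rescaled form is thus equivalent over \(E\) to
\(\operatorname{diag}(1,1,-1)\).
\end{proof}

\subsection{The exponents}

The values of \(\lambda(\Gamma_w)\) in the table are those of
\cite[Theorem~7.1]{KM}. We recall how they follow from \eqref{eq:KM}.

Let \(\mu_0,\dots,\mu_{n+2}\in(0,1)\) have sum \(2\), and place the point of weight
\(\mu_0\) at infinity. The remaining points, modulo affine maps, are parametrized
by \(\mathbb P^n\). Let \(H\) be the hyperplane class. Let \(E_i\) be the
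exceptional divisor over the point where all finite points other than \(x_i\)
coincide. The Hodge line is spanned by
\[
   \prod_{i\ge1}(x-x_i)^{-\mu_i}\,dx.
\]
The norm of this form is homogeneous of degree \(\mu_0-1\) in the \(x_i\). When a
cluster of total weight \(m\) shrinks to diameter \(u\), the norm is of order
\(u^{\min(0,1-m)}\), up to logarithmic factors. Suppose that
\(\mu_0+\mu_i+\mu_j\ge1\) for all distinct \(i,j\ge1\). Then the parabolic Hodge
class is
\begin{equation}\label{eq:hodge-class}
   L_\mu=(1-\mu_0)H-\sum_{i\ge1}(1-\mu_0-\mu_i)_+\,E_i.
\end{equation}

Take \(w_0=7\) in the first, second and fourth rows of the table, and \(w_0=5\) in
the third. Conjugate by \(j=5\) and \(j=7\), respectively. The conjugate weights
then have sum \(2\), and the weight at infinity is \(11/12\). Formula
\eqref{eq:hodge-class} applies to both systems of weights and gives
\(L_\sigma=H/12\). Hence
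\[
   \lambda(\Gamma_w)
   =\frac{(12-w_0)^{n-1}}{(12-w_0)^n-\sum_{i\ge1}(12-w_0-w_i)_+^{\,n}}.
\]
For the four rows this is
\[
   \frac5{25-12}=\frac5{13},\qquad
   \frac5{25-8}=\frac5{17},\qquad
   \frac7{49-27}=\frac7{22},\qquad
   \frac{25}{125-32}=\frac{25}{93}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:DM}]
Each of the four exponents is less than \(1/2\). By Lemma~\ref{lem:lambda},
Theorem~\ref{thm:main} applies to \(\Gamma\) and \(g\Gamma g^{-1}\) with
\(\lambda=2\lambda(\Gamma)\). This gives the assertions on the limit set and the
critical exponent. Since \(\Gamma\) is non-arithmetic, its commensurator is
discrete by Margulis's theorem \cite{Margulis}. For \(g\) outside the
commensurator the intersection has infinite index. Such \(g\) exist because
\(\bG(F)\) is dense in \(G\). This proves (1).

For (2), the first lattice is cocompact and the other two are not. The second and
third are incommensurable up to conjugation by \cite[Theorems~1.2 and~1.3]{KM}.
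By Lemma~\ref{lem:same-group}, we may conjugate all three into one \(F\)-group.
Since
\[
   \frac5{13}+\frac5{17}+\frac7{22}=\frac{4847}{4862}<1,
\]
Theorem~\ref{thm:main} applies with \(k=3\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Veech}]
Take \(\bG=\mathrm{PGL}_2\) over \(F\). For each surface, the action of the affine
group on real homology is the sum of the standard representation of the Veech group
and its Galois conjugate \cite{McMullen}. This action preserves integral homology,
so the Veech group is integral in \(\bG\). The number \(\lambda(\Gamma_i)\) is the
second Lyapunov exponent of the Hodge bundle over the Teichm\"uller curve. For a
form with a double zero it equals \(1/3\), by Bainbridge's theorem
\cite{Bainbridge}. Theorem~\ref{thm:main} therefore applies with \(\lambda=2/3\),
and the intersection is of the first kind. A finitely generated Fuchsian group of
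the first kind is a lattice, which gives the last assertion.
\end{proof}

\end{document}
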